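\documentclass[a4paper,11pt]{article}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]{\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}{\end{genericthm*}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title{A SECOND MAIN THEOREM WITH THE SHARP CONSTANT\\ FOR GENERIC DIVISORS WITH MANY COMPONENTS IN $\PP^n(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
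\maketitle

\begin{abstract}
For almost every family of $q$ hypersurfaces in $\PP^n(\C)$, every entire curve of finite lower order satisfies the defect relation conjectured by Griffiths, Noguchi and Vojta, with truncation at level one and with the constant $n+1+\epsilon$, once $O(\log q)$ of the hypersurfaces are removed. The constant $n+1$ is optimal.
\end{abstract}

\section{Introduction and the main result}

Kobayashi's conjecture predicts that a generic hypersurface of large degree in projective space is hyperbolic, and that so is its complement. Examples of degree quadratic in the dimension were given by Shiffman and Zaidenberg \cite{SZ}, and by Huynh \cite{Huynh}, who deformed a union of hyperplanes. Recently, Guo, Hou and Xie \cite{GHX1} obtained the optimal linear degree bounds for almost every hypersurface of large dimension.

The quantitative problem behind these results is to know how often an entire curve $f\colon\C\to\PP^n(\C)$ must meet a simple normal crossing divisor $D$. Write $T_f(r)$ for the characteristic function of $f$, and $N^{[1]}_f(r,D)$ for the counting function in which each point of $f^{-1}(D)$ counts once, whether or not it is a tangency or lies over a crossing. The conjecture of Griffiths \cite{Griffiths}, in the truncated form of Noguchi \cite[\S4.10]{NW} and Vojta \cite{Vojta}, asserts that
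\begin{equation}\label{conj}
(\deg D-n-1-\epsilon)\,T_f(r)\leq N^{[1]}_f(r,D)
\end{equation}
for Zariski dense $f$, outside a set of radii of finite measure. The same counting function governs the construction of \cite{Huynh}, where one has to exclude curves meeting a union of hyperplanes only along some of its crossings.

For hyperplanes, Cartan \cite{Cartan} obtained the constant $n+1$ with multiplicities truncated at level $n$. For hypersurfaces, the theorems of Eremenko and Sodin \cite{ES} and of Ru \cite{Ru} count multiplicities in full, and their defect relations do not improve with the degree. Truncation at level one was reached on semi-abelian varieties by Noguchi, Winkelmann and Yamanoi \cite{NWY}. It was reached for generic hypersurfaces of very high degree, with a coefficient far from the one in \eqref{conj}, by Huynh, Vu and Xie \cite{HVX} and by Brotbek and Deng \cite{BD}. Very recently, Guo, Hou and Xie \cite{GHX2} proved the conjecture on surfaces. For $n\geq3$ it is open, even for generic hyperplanes and curves of finite order.

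In this note, we obtain the constant $n+1$ together with truncation at level one, in every dimension and for components of any degree. Let $\{D_j\}_{1\leq j\leq q}$ be hypersurfaces $D_j=\{F_j=0\}$ of degrees $d_j$. For a subset $J$ of $\Q:=\{1,\dots,q\}$, we set
\[
D=\textstyle\bigcup_{j\in\Q}D_j,\qquad D^J=\bigcup_{j\in\Q\setminus J}D_j.
\]
The words \textsl{almost every} refer to the Lebesgue measure on the coefficients of $(F_1,\dots,F_q)$. Entire curves are nonconstant.

\begin{namedthm*}{Main Theorem}
Let $n\geq2$, $d\geq1$, $K\geq 2$ and $\epsilon>0$. There is a constant $C=C(n,d,K,\epsilon)$ such that, for all $q\geq2$ and all $d_1,\dots,d_q\leq d$, almost every family $\{D_j\}_{1\leq j\leq q}$ in $\PP^n(\C)$ has the following property. For every entire curve $f$ with $f(\C)\not\subset D$, and every sufficiently large $r$ with $T_f(9r)\leq K\,T_f(r)$, there is a set $J\subset\Q$ with $|J|\leq C\log q$ such that
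\[
(\deg D^J-n-1-\epsilon)\,T_f(r)\leq N^{[1]}_f(r,D^J).
\]
The statement becomes false if $n+1$ is replaced by a smaller number.
\end{namedthm*}

The exceptional set of families does not depend on $f$, and no nondegeneracy of $f$ is assumed. If $f$ has finite lower order $\lambda$, the condition on $r$ holds for $K=9^{\lambda+1}$ along a sequence tending to infinity, and $J$ is constant along a subsequence. This gives a relation for the truncated defects
\[
\Theta_f(D_j)=\liminf_{r\to\infty}\Big(1-\frac{N^{[1]}_f(r,D_j)}{d_j\,T_f(r)}\Big).
\]

\begin{namedthm*}{Corollary}
For almost every family of $q\geq 2$ hypersurfaces of degree $d$ in $\PP^n(\C)$, and every entire curve $f$ of lower order at most $\lambda<\infty$ not contained in their union, one has
\[
\sum_{j\notin J}\Theta_f(D_j)\leq\frac{n+1+\epsilon}{d}
\]
for some set $J$ with $|J|\leq C\log q$, where $C=C(n,d,\lambda,\epsilon)$. In particular, if no single defect exceeds $\epsilon/(Cd\log q)$, the sum of all $q$ defects is at most $(n+1+2\epsilon)/d$.
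\end{namedthm*}

This falls short of the full conjecture \eqref{conj} in three respects: the divisor is generic, the growth of $f$ is restricted, and some components are removed, so that the theorem has content only for large $q$. Without a nondegeneracy assumption, some removal is necessary. Indeed, for hyperplanes, take the line joining $\cap_{j\leq n}D_j$ to $\cap_{n<j\leq2n}D_j$. The exponential map onto this line minus these two points satisfies $N^{[1]}_f(r,D)\leq(q-2n)\,T_f(r)+O(1)$.

The method builds on \cite{GHX1}, from which we take the idea of approximating disks by polynomials and of producing variations of small norm by the coarea formula. Forming a determinant of such variations goes back to Clemens \cite{Clemens}, and to Chen \cite{Chen} in the logarithmic case. Two further points give the sharp constant. First, all tangencies and crossings are kept \emph{exactly}, on a variety whose degree is so small that only $O(\log q)$ directions in the space of equations can be obstructed. Second, an infinitesimal automorphism of $\PP^n(\C)$ can then be cut into variations each of which moves only one component outside a fixed small set.

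\section{Preparations}

We write $\D_s=\{|z|<s\}$ and $\D=\D_1$, and we denote by $\M_s(v)$ the mean of $v$ on $\partial\D_s$.

\subsection{Subharmonic functions}

We use the standard compactness of sequences of subharmonic functions, and Hartogs' lemma \cite[Theorems 3.2.12, 3.2.13]{Hormander}. Convergence of subharmonic functions in $L^1_{\rm loc}$ implies convergence of their circle means. We also need the potential-theoretic theorem of Eremenko and Sodin \cite{ES}.

\begin{thm}\label{ES}
Let $u,u_1,\dots,u_q$, with $q>2n$, be subharmonic functions on a disk, none identically $-\infty$. If $u=\max_{j\in I}u_j$ for every set $I$ of $n+1$ indices, then $\sum_j\Delta u_j\geq(q-2n)\,\Delta u$.
\end{thm}

The following consequence is in the spirit of Weitsman's theorem on defects \cite{Weitsman}.

\begin{lem}\label{proximity}
Let $u,u_1,\dots,u_q$ be as in Theorem~\ref{ES} on $\D_8$, with $u\leq K$ and $u_j(0)\geq0$ for all $j$. Then $\|u\|_{L^2(\partial\D)}$ is bounded in terms of $K$. Moreover, for every $\delta>0$ there is a set $J$, of cardinality bounded in terms of $n,K,\delta$ only, such that $\sum_{j\notin J}\M_1(u-u_j)\leq\delta$.
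\end{lem}

\begin{proof}
Any difference $v$ of subharmonic functions on $\D_8$ satisfies
\begin{equation}\label{L2}
\|v\|_{L^2(\partial\D)}\leq c\,\big(\|v\|_{L^1(\D_4)}+(\Delta v)^+(\D_4)\big)
\end{equation}
with an absolute constant $c$. Indeed, testing $\Delta v$ against a cutoff function bounds its total variation on $\D_3$. In the Riesz decomposition on $\D_3$, the kernels $\log|z-\zeta|$ are uniformly bounded in $L^2(\partial\D)$, and the harmonic part is controlled by its $L^1$ norm.

Since $u\leq K$ and $0\leq\M_s(u)\leq K$ for $s<8$, both $\|u\|_{L^1(\D_4)}$ and $\Delta u(\D_4)$ are $O(K)$. The first assertion follows.

Set $v_j=u-u_j\geq0$. At any point where these functions are defined, at most $n$ of them are nonzero. For every $I\subset\Q$ we have $\sum_{j\in I}\Delta v_j\leq2n\,\Delta u$, trivially if $|I|\leq2n$ and by Theorem~\ref{ES} otherwise. Comparing densities with respect to a common measure, we deduce that
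\[
\textstyle\sum_j(\Delta v_j)^+\leq2n\,\Delta u.
\]
Furthermore, $\M_s(2nu-\sum_jv_j)$ increases with $s$, and its limit at $s=0$ is $2nu(0)-\sum_jv_j(0)\geq0$. Hence $\sum_j\M_s(v_j)\leq2nK$. By \eqref{L2}, we get $\sum_j\|v_j\|_{L^2(\partial\D)}\leq c'$ with $c'=c'(n,K)$.

Let $\sigma_j$ be the normalized length of $\{v_j>0\}\cap\partial\D$, so that $\sum_j\sigma_j\leq n$. By the Cauchy--Schwarz inequality, the set $J=\{j:\sigma_j>(\delta/c')^2\}$ has the required properties.
\end{proof}

\subsection{Interpolation}

\begin{lem}\label{interpolation}
Let $K,L,S\geq0$ and $t\geq1$ be integers, and set $\Lambda=2S+6(K+L+3)$. Let $h$ be holomorphic near $\overline\D_4$, with values in $\C^{n+1}$ and $|h|\leq e^{Kt}$ on $\overline\D_4$. Let $P$ be a monic polynomial of degree at most $St$ with all roots in $\overline\D$. Then there is a polynomial map $g$ of degree less than $\Lambda t$ such that
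\[
g\equiv h\ \bmod z^2P^2,\qquad |g-h|+|g'-h'|\leq\tfrac12e^{-Lt}\quad\text{on }\overline\D.
\]
\end{lem}

\begin{proof}
Set $\Pi=z^{\Lambda t-2\deg P}P^2$, and let $g$ be the Hermite interpolation polynomial of $h$ at the zeros of $\Pi$. For $|z|\leq3/2$,
\[
|h(z)-g(z)|=\Big|\frac{\Pi(z)}{2\pi i}\int_{|\zeta|=4}\frac{h(\zeta)\,d\zeta}{\Pi(\zeta)(\zeta-z)}\Big|\leq2\,(5/6)^{\Lambda t}e^{Kt}\leq2e^{-(L+3)t}.
\]
Cauchy's inequality gives the estimate for the derivative.
\end{proof}

\subsection{Volume and degree}

The next lemma is a form of the coarea argument of \cite[\S2.4]{GHX1}.

\begin{namedthm*}{Volume Lemma}
Let $\mathcal A$ and $E$ be Hermitian spaces of dimensions $M$ and $N$, and let $W\subset\mathcal A\times E$ be an irreducible algebraic variety. Assume that the projection $B\subset\mathcal A$ of $W\cap\{|a|\leq1,\ |x|\leq1\}$ has positive volume. Then every dense Zariski open subset of $W$ contains a smooth point $(a,x)$, with $|a|\leq1$ and $|x|\leq N+2$, at which the singular values $s_1,\dots,s_M\leq1$ of the projection $T_{(a,x)}W\to\mathcal A$ satisfy
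\[
\prod_{i=1}^Ms_i^2\geq\frac{\vol B}{e^4\,\pi^M(N+3)^{2M}\deg W}.
\]
\end{namedthm*}

\begin{proof}
The variety $W$ dominates $\mathcal A$, so $\dim W=M+k$ with $0\leq k\leq N$. Set $\rho=N+1$ and $U=W\cap\{|a|\leq1,\ |x|\leq\rho+1\}$. For almost every $a\in B$, the fiber of $W$ has pure dimension $k$. By Lelong's inequality \cite[\S15]{Chirka}, its part in $U$ has volume at least $\pi^k\rho^{2k}/k!$. The coarea formula therefore gives
\[
\int_U\prod_is_i^2\geq\frac{\pi^k\rho^{2k}}{k!}\,\vol B.
\]
On the other hand, $U$ lies in a ball of radius $\rho+2$, whence
\[
\vol U\leq\deg W\cdot\frac{\pi^{M+k}(\rho+2)^{2(M+k)}}{(M+k)!}.
\]
Since $(1+2/\rho)^{2k}\leq e^4$, the mean of $\prod_is_i^2$ on $U$ satisfies the stated bound. The bound thus holds on a subset of positive volume, which meets every dense Zariski open set.
\end{proof}

\section{Proof of the Main Theorem}

Let $V_j$ be the space of forms of degree $d_j$ on $\C^{n+1}$. We equip $\mathcal A=\bigoplus_{j\in\Q}V_j$ with the Hermitian norm given by the coefficients. A point $a=(F_1,\dots,F_q)$ of $\mathcal A$ is called \textsl{regular} if $\sum_jD_j$ is a reduced simple normal crossing divisor. The regular points form a dense Zariski open set.

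\medskip
\textit{Marked disks.} Let $g$ be a holomorphic map from a plane domain to $\C^{n+1}$. A \textsl{marking} of $g$ with respect to $a$ is a family $\tau=(\tau_I)$ of monic polynomials with roots in this domain, indexed by the subsets $I\subset\Q$ with $1\leq|I|\leq n$, such that:
\begin{itemize}
\item[\textbf{(M1)}] $\tau_I$ divides $F_j(g)$ for all $j\in I$, and $\tau_{\{j\}}$ also divides $(F_j(g))'$;
\item[\textbf{(M2)}] no $F_j(g)$ vanishes identically, $g$ is nonzero at the roots of all the $\tau_I$, and $\prod_{|I|\geq2}\tau_I$ has only simple roots.
\end{itemize}
Thus $\tau_{\{j\}}$ records tangencies, and the other $\tau_I$ record crossings. We set $\deg\tau=\sum_I\deg\tau_I$ and, for $J\subset\Q$,
\[
\tau^J=\prod_{j\notin J}\tau_{\{j\}}\prod_{|I\setminus J|\geq2}\tau_I^{\,|I\setminus J|-1}.
\]
At a root $z_0$ of $\tau^J$, writing $\alpha_j=\ord_{z_0}F_j(g)$, we have
\begin{equation}\label{order}
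\ord_{z_0}\tau^J\leq\sum_{j\notin J}\alpha_j-1.
\end{equation}
Indeed, if $k$ indices $j\notin J$ have $\alpha_j>0$, the first product contributes at most $\sum_{j\notin J}\alpha_j-k$, and the second at most $k-1$.

\begin{lem}\label{degree}
Fix an integer $\ell\geq1$ and the degrees of the $\tau_I$, with sum at most $\ell$. Let $\mathcal V$ be the algebraic set of all $(a,g,\tau,y)$, with $g$ polynomial of degree at most $\ell$ and $y\in\C$, which satisfy \textbf{(M1)} and one equation $y\,\Gamma(g)=1$, where $\Gamma$ is a polynomial of degree $n+1$ in the coefficients of $g$. Then the sum of the degrees of the irreducible components of $\mathcal V$ is at most $\exp(C_1\ell\log q)$, with $C_1=C_1(n,d)$.
\end{lem}

\begin{proof}
We use the remainder tree of computer algebra \cite{BM}. There are at most $q^n$ sets $I$. Place them at the leaves of a binary tree of depth at most $n\log_2q+1$. For a vertex $\nu$, let $P_\nu$ be the product of the $\tau_I^2$ over the leaves below $\nu$, and let $g_\nu$ be the remainder of $g$ modulo $P_\nu$. Take as new unknowns the coefficients of $P_\nu$, of $g_\nu$, and of the quotients in the following identities:
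\begin{align*}
&g=P_\nu h_\nu+g_\nu&&\text{at the root,}\\
&P_\nu=P_{\nu'}P_{\nu''},\quad g_\nu=P_{\nu'}h_{\nu'}+g_{\nu'}=P_{\nu''}h_{\nu''}+g_{\nu''}&&\text{at a vertex with children $\nu',\nu''$,}\\
&P_I=\tau_I^2,\quad F_j(g_I)=\tau_I\,k_{I,j}\quad(j\in I)&&\text{at a leaf $I$,}\\
&(F_j(g_I))'=\tau_I\,k_j&&\text{at a leaf $I=\{j\}$.}
\end{align*}
Since $g\equiv g_I$ modulo $\tau_I^2$, this system is solvable exactly when \textbf{(M1)} holds. The new unknowns are then polynomial functions of $(a,g,\tau)$, because all divisions are by monic polynomials.

On each level of the tree, the degrees of the $P_\nu$ add up to at most $2\ell$. Hence, together with $y\,\Gamma(g)=1$, we have $O_{n,d}(\ell\log q)$ scalar equations, each of degree at most $\max(d+1,n+2)$. B\'ezout's inequality \cite[Example 12.3.1]{Fulton} gives the bound for their zero set. This set is mapped isomorphically onto $\mathcal V$ by a linear projection, which does not increase degrees.
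\end{proof}

\textit{Logarithmic variations.} Let $a$ be regular, let $g$ be a polynomial map, and let $\tau$ be a marking of $g$. Consider a pair $(G,A)$, where $G=(G_j)\in\mathcal A$ and $A$ is a polynomial map to $\C^{n+1}$. We call it a \textsl{logarithmic variation} if, for each root $z_0$ of $\prod_I\tau_I$, there is a number $c\in\C$ such that
\begin{equation}\label{log}
\ord_{z_0}\big(G_j(g)+dF_j(g)\cdot(A+c\,g')\big)\geq\ord_{z_0}F_j(g),\qquad\forall\,j\in\Q.
\end{equation}
Logarithmic variations form a vector space. The \textsl{support} of $(G,A)$ is the set of $j$ with $G_j\neq0$.

\begin{lem}\label{divisibility}
If $(G^1,A^1),\dots,(G^{n-1},A^{n-1})$ are logarithmic variations with supports in $J$, then $\tau^J$ divides $\det(g,g',A^1,\dots,A^{n-1})$.
\end{lem}

\begin{proof}
Let $z_0$ be a root of $\tau^J$, and keep the notation of \eqref{order}. Since $a$ is regular and $g(z_0)\neq0$, the covectors $dF_j(g)$ with $j\notin J$ and $\alpha_j>0$ are part of a holomorphic frame near $z_0$. We compute the determinant in this frame, after adding to each $A^i$ the multiple of $g'$ given by \eqref{log}. In the row of $dF_j(g)$, the first entry is $d_jF_j(g)$, the second has order $\alpha_j-1$, and all the others have order at least $\alpha_j$. Each term of the determinant uses the second column only once. So its order is at least $\sum_{j\notin J}\alpha_j-1$, and \eqref{order} concludes the proof.
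\end{proof}

\textit{Deformation lemma.} Let $\Lambda,t$ be positive integers, and let $p$ be a polynomial in one variable with coefficients in $\mathbb Q(i)$. A polynomial map $g$ with a marking $\tau$ is called \textsl{$(\Lambda,p,t)$--admissible} if $\deg g\leq\Lambda t$, $\deg\tau\leq\Lambda t$, all roots of the $\tau_I$ lie in $\overline\D$, and
\[
|g(0)|=1,\qquad|g(0)\wedge g'(0)|\geq1,\qquad|g|+|g'|\leq e^{t\re p}\quad\text{on }\partial\D.
\]

\begin{namedthm*}{Deformation Lemma}
Almost every $a\in\mathcal A$ has the following property. For all $\Lambda$ and $p$, all rational $\delta>0$, all sufficiently large $t$, and every $(\Lambda,p,t)$--admissible pair $(g,\tau)$, there is a set $J\subset\Q$ such that
\begin{equation}\label{key}
|J|\leq n-1+\frac{nC_1\Lambda\log q}{\delta},\qquad\log\frac1{|\tau^J(0)|}\leq\big((n+1)\re p(0)+\delta\big)\,t.
\end{equation}
\end{namedthm*}

\begin{proof}
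There are countably many triples $(\Lambda,p,\delta)$, so we may fix one. The property is invariant under scaling of $a$. Let $B_t$ be the set of $a$ with $|a|\leq1$ which carry a \emph{bad} pair, namely an admissible pair for which no $J$ satisfies \eqref{key}. By the Borel--Cantelli lemma, it suffices to show that $B_t$ has outer measure at most $t^{-2}$ for large $t$. Suppose that this fails for a large $t$. In what follows, implied constants may depend on $n,d,q,\Lambda,p,\delta$, but not on $t$.

\smallskip
\textbf{Step 1: choice of a variety.} To a bad pair we attach the following data: the degrees of the $\tau_I$; the nonnegative integers
\[
w_I=\min\big(t^2,\ \lfloor-\log|\tau_I(0)|\rfloor\big);
\]
and indices $i_0,i_1,i_2$, with $i_1\neq i_2$, which maximize the modulus of
\[
\Gamma(g)=g_{i_0}(0)^{n-1}\,\big(g_{i_1}g_{i_2}'-g_{i_2}g_{i_1}'\big)(0).
\]
There are $t^{O(1)}$ possible data, and $y=1/\Gamma(g)$ is $O(1)$. Let $w^J$ be the sum of the $w_I$, each weighted by the exponent of $\tau_I$ in $\tau^J$. Since the pair is bad,
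\begin{equation}\label{bad}
w^J\geq\big((n+1)\re p(0)+\delta\big)\,t-O(1)
\end{equation}
for every $J$ satisfying the first inequality of \eqref{key}. Note that \eqref{bad} is a property of the data alone.

Set $\|A\|^2=\M_1(|A|^2e^{-2t\re p})$. For given data, let $E$ be the space of triples $x=(g,\tau,y)$, the coordinates of $\tau$ being its nonleading coefficients. We equip $E$ with the Hermitian norm
\[
|x|^2=c_0\Big(\|g\|^2+\|g'\|^2+|y|^2+4^{-\Lambda t}|\tau|^2+\sum_{\deg\tau_I>0}e^{2w_I}|\tau_I(0)|^2\Big).
\]
Here $c_0>0$ is independent of $t$, and so small that $|x|\leq1$ for all bad pairs with these data.

Consider, for all possible data, those components of the set $\mathcal V$ of Lemma~\ref{degree}, with $\ell=\Lambda t$, which contain a bad pair with these data. The corresponding sets $B$ of the Volume Lemma cover $B_t$. So one of these components $W$ satisfies
\[
\frac{\vol B}{\deg W}\geq t^{-O(1)}\exp(-C_1\Lambda t\log q).
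\]

\smallskip
\textbf{Step 2: choice of a point.} Condition \textbf{(M2)} is Zariski open, because the $\tau_I$ are monic, and it holds at some point of $W$. Also, $W$ dominates $\mathcal A$. Hence there is a smooth dense Zariski open set $W^\circ\subset W$ on which $a$ is regular and $\tau$ is a marking. After shrinking $W^\circ$, the distinct roots of $\prod_I\tau_I$ are locally holomorphic functions on $W^\circ$, and the orders of the $F_j(g)$ at these roots are locally constant.

If $z_0$ is such a root and $\alpha_j=\ord_{z_0}F_j(g)$, then $F_j(g(z_0+z))$ stays divisible by $z^{\alpha_j}$ as we move in $W^\circ$. Differentiating, we see that every tangent vector $(G,A,\dot\tau,\dot y)$ to $W^\circ$ gives a logarithmic variation $(G,A)$, the number $c$ in \eqref{log} being the derivative of $z_0$.

From now on, $(a,g,\tau,y)$ denotes the point of $W^\circ$ provided by the Volume Lemma. It need not be admissible. However, since $\dim E=O(t)$, it satisfies
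\begin{equation}\label{bounds}
|a|\leq1,\qquad\|g\|+\|g'\|+|y|=O(t),\qquad|\tau_I(0)|=O(t\,e^{-w_I}),
\end{equation}
and $\prod_is_i^2\geq t^{-O(1)}\exp(-C_1\Lambda t\log q)$. Set $\beta=\delta/n$. For large $t$, the number $\kappa$ of singular values smaller than $e^{-\beta t}$ is then at most $C_1\Lambda\log q/\beta$. We obtain a subspace $\mathcal A'\subset\mathcal A$ of codimension $\kappa$ such that every $G\in\mathcal A'$ belongs to a logarithmic variation $(G,A)$ with $\|A\|=O(e^{\beta t}|G|)$.

\smallskip
\textbf{Step 3: cutting the automorphisms.} Choosing a Pl\"ucker coordinate of $\mathcal A'$ of maximal modulus, we find $\kappa$ coordinates of $\mathcal A$ such that $\mathcal A'$ is the graph, over the remaining coordinates, of a linear map of norm $O(1)$. Let $J_0$ be the set of $j$ for which $V_j$ carries one of these $\kappa$ coordinates, so that $|J_0|\leq\kappa$. Then for $j\notin J_0$ and $H\in V_j$, there is a logarithmic variation $(G,A)$ with
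\begin{equation}\label{small}
G_j=H,\qquad\text{support in }J_0\cup\{j\},\qquad\|A\|=O(e^{\beta t}|H|).
\end{equation}

Let $\xi$ be an endomorphism of $\C^{n+1}$ of norm at most one, and define forms $H_j(X)=-dF_j(X)\cdot\xi X$. The pair $((H_j),\xi g)$ is a logarithmic variation, because $H_j(g)+dF_j(g)\cdot\xi g=0$. Subtract from it, for each $j\notin J_0$, the variation \eqref{small} associated with $H_j$. What remains has support in $J_0$. Thus $\xi g$ is a sum of at most $q+1$ maps $A$ with $\|A\|=O(te^{\beta t})$, each belonging to a logarithmic variation whose support has at most one element outside $J_0$.

We apply this to the $n-1$ endomorphisms $\xi X=X_{i_0}e_i$, $i\neq i_1,i_2$, where $(e_i)$ is the standard basis. Denoting them by $\xi_1,\dots,\xi_{n-1}$, we have
\[
\det(g,g',\xi_1g,\dots,\xi_{n-1}g)(0)=\pm\Gamma(g)=\pm1/y.
\]
By multilinearity and \eqref{bounds}, there are pieces $A^i$ of the $\xi_ig$ such that $\Omega=\det(g,g',A^1,\dots,A^{n-1})$ satisfies $\log|\Omega(0)|\geq-O(\log t)$. The corresponding variations have supports in a set $J$ with $|J|\leq\kappa+n-1$. This set satisfies the first inequality of \eqref{key}.

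\smallskip
\textbf{Step 4: Jensen's formula.} By concavity of the logarithm, $\M_1(\log|A|)\leq t\re p(0)+\log\|A\|$ for every polynomial map $A$. Hadamard's inequality then gives
\[
\M_1(\log|\Omega|)\leq(n+1)\,t\re p(0)+(n-1)\beta t+O(\log t).
\]
By Lemma~\ref{divisibility}, $\Omega/\tau^J$ is a polynomial. Since $\tau^J$ is monic, $\M_1(\log|\tau^J|)\geq0$. Therefore
\[
\log|\Omega(0)|-\log|\tau^J(0)|\leq\M_1(\log|\Omega/\tau^J|)\leq\M_1(\log|\Omega|).
\]
Combining this with \eqref{bounds}, we get
\[
w^J\leq(n+1)\,t\re p(0)+(n-1)\beta t+O(\log t).
\]
As $(n-1)\beta<\delta$, this contradicts \eqref{bad} for large $t$.
\end{proof}

\begin{proof}[Passage to entire curves and proof of the inequality]
We may assume $q>2n$, since otherwise $J=\Q$ is allowed for large $C$. Fix a regular $a$ as in the Deformation Lemma, and a rational $\delta>0$ with $(2n+4)\,\delta<\epsilon$. Let $r_k\to\infty$ be radii with $T_f(9r_k)\leq K\,T_f(r_k)$. It suffices to find $J$ along a subsequence, with $C$ depending only on $n,d,K,\epsilon$.

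After a translation of the variable, we may assume that $f(0)\notin D$ and that $f$ is an immersion at $0$. This changes the characteristic and counting functions at the radii $r_k$ and $8r_k$ by $o(T_f(r_k))$. Indeed, the logarithmic weights change by $O(1/(1+|z|))$, and the measures involved have mass $O(T_f(r_k))$ on the disk of radius $17r_k/2$. Replacing $K$ by $\lceil K\rceil+1$, we thus have $T_f(8r_k)\leq K\,T_f(r_k)$ with $K$ an integer.

Set $t=t_k=\lceil T_f(r_k)\rceil$. Choose a holomorphic lift $f_k$ of $z\mapsto f(r_kz)$ to $\C^{n+1}\setminus\{0\}$, near $\overline\D_8$, such that $|f_k|$ is constant on $\partial\D_8$ and $|f_k(0)|=1$. Then
\[
|f_k|\leq e^{Kt}\ \text{ on }\overline\D_8,\qquad\M_1(\log|f_k|)=T_f(r_k),\qquad|f_k(0)\wedge f_k'(0)|\to\infty.
\]
After extraction, we have subharmonic limits on $\D_8$,
\[
u=\lim\frac{\log|f_k|}{t},\qquad u_j=\lim\frac{\log|F_j(f_k)|}{d_j\,t},
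\]
with $u\leq K$, $u_j(0)\geq0$ and $\M_1(u)=1$. Any $n+1$ of the $D_j$ have empty intersection, so $u=\max_{j\in I}u_j$ whenever $|I|=n+1$. Let $N_f(r,D_j)$ be the counting function with multiplicities. By Jensen's formula, $N_f(r_k,D_j)/t$ tends to $d_j\M_1(u_j)$. Lemma~\ref{proximity} gives a set $J_1$, of cardinality bounded in terms of $n,d,K,\delta$, such that for every $J\supset J_1$ and all large $k$,
\begin{equation}\label{FMT}
\sum_{j\notin J}N_f(r_k,D_j)\geq(\deg D^J-\delta)\,t.
\end{equation}

We now apply the Deformation Lemma twice. The first application bounds the number of tangencies and crossings, and the second gives the sharp constant.

\smallskip
\textbf{First application.} Set
\[
S=2(n+1)(K+1)+3,\quad\Lambda_1=2S+6(K+3),\quad m=n-1+nC_1\Lambda_1\log q,\quad b=\lfloor t/m\rfloor.
\]
Consider the markings $\tau$ of $f_k$ with roots in $\overline\D$ such that $\tau_I=1$ for $|I|>2$ and
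\[
\deg\tau\leq St,\qquad\sum_{I\ni j}\deg\tau_I\leq b,\quad\forall\,j\in\Q.
\]
Choose one of maximal degree. We claim that $\deg\tau<St$ for large $k$.

Suppose that $\deg\tau=St$. Halving the roots, we get a marking $\hat\tau$ of $h(z)=f_k(2z)$ with roots in $\overline\D_{1/2}$. Apply Lemma~\ref{interpolation} to $h$, with $P=\prod_I\hat\tau_I$ and $L=0$. The congruence shows that $\hat\tau$ is also a marking of the resulting polynomial map $g$, and that $g$ and $h$ have the same $1$--jet at $0$. The pair $(g,\hat\tau)$ is therefore $(\Lambda_1,K+1,t)$--admissible. By the Deformation Lemma, with $1$ in place of $\delta$, some $J$ with $|J|\leq m$ satisfies
\[
\deg\hat\tau^J\cdot\log2\leq\log\frac1{|\hat\tau^J(0)|}\leq\big((n+1)(K+1)+1\big)\,t=\frac{S-1}2\,t.
\]
But $\deg\hat\tau^J\geq St-mb\geq(S-1)\,t$, and $\log2>1/2$. This proves the claim.

Let $J_2$ be the set of $j$ with $\sum_{I\ni j}\deg\tau_I=b$. For large $k$, we have $|J_2|\leq2St/b\leq3Sm$. By maximality, if $j\notin J_2$, a zero of order $\alpha$ of $F_j(f_k)$ in $\overline\D$ is a root of order $\alpha-1$ of $\tau_{\{j\}}$. For the same reason, a point of $\overline\D$ mapped into two components of $D^{J_2}$ is a root of some $\tau_I$ with $|I|=2$.

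Define a new marking $\sigma$ of $f_k$ as follows. If $I$ meets $J_2$, set $\sigma_I=1$. For $j\notin J_2$, set $\sigma_{\{j\}}=\tau_{\{j\}}$. For the other $I$, let $\sigma_I$ have as simple roots the points $z\in\overline\D$ with
\[
\{j\notin J_2:F_j(f_k(z))=0\}=I.
\]
By the preceding paragraph, $\deg\sigma\leq\deg\tau<St$. Moreover, $\sigma$ records all tangencies and crossings for $D^{J_2}$ in $\overline\D$. Hence, for every $J\supset J_2$,
\begin{equation}\label{excess}
\sum_{j\notin J}N_f(r_k,D_j)-N^{[1]}_f(r_k,D^J)=\log\frac1{|\sigma^J(0)|}+O(1).
\end{equation}

\smallskip
\textbf{Second application.} By the $L^2$ bound of Lemma~\ref{proximity}, there is a positive integer $L=L(K,\delta)$ with $\M_1(\max(u,-L))\leq1+\delta$. Since $u$ is upper semicontinuous, we can choose a polynomial $p$ with coefficients in $\mathbb Q(i)$ such that
\[
\re p>\max(u,-L)\quad\text{on }\partial\D,\qquad\re p(0)\leq1+2\delta.
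\]
On a closed annulus around $\partial\D$, we have $u<\re p-\gamma$ for some $\gamma>0$. Hartogs' lemma, and Cauchy's inequality on disks of radius $1/t$, then give $|f_k|+|f_k'|\leq\frac12e^{t\re p}$ on $\partial\D$ for large $k$.

Lemma~\ref{interpolation}, applied to $f_k$ and $P=\prod_I\sigma_I$, provides a polynomial map $g$ such that $(g,\sigma)$ is $(\Lambda_2,p,t)$--admissible, where $\Lambda_2=2S+6(K+L+3)$. Although $p$ depends on $f$, the number $\Lambda_2$ does not. The Deformation Lemma gives a set $J_3$ with
\[
|J_3|\leq n-1+\frac{nC_1\Lambda_2\log q}\delta,\qquad\log\frac1{|\sigma^{J_3}(0)|}\leq\big(n+1+(2n+3)\,\delta\big)\,t.
\]
Set $J=J_1\cup J_2\cup J_3$. Then $|J|\leq C\log q$ with $C=C(n,d,K,\epsilon)$. The polynomial $\sigma^J$ divides $\sigma^{J_3}$, whose roots lie in $\overline\D$, so the last estimate also holds for $\sigma^J$. From \eqref{FMT} and \eqref{excess}, we conclude that
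\[
N^{[1]}_f(r_k,D^J)\geq\big(\deg D^J-n-1-(2n+4)\,\delta\big)\,t-O(1).
\]
Since $(2n+4)\,\delta<\epsilon$, this gives the required inequality for large $k$, also for the curve before translation.
\end{proof}

\begin{proof}[Optimality of the constant and end of the proof of the Main Theorem]
Let $e\geq2$ and $q=(n+1)e+n-3$. We show that a generic family of $q$ hypersurfaces of given degrees admits a rational curve of degree $e$ tangent to all of them.

Let $\varphi\colon\PP^1(\C)\to\PP^n(\C)$ be an immersion of degree $e$, given by $n+1$ polynomials, and let $N_\varphi$ be its normal bundle. Then $h^0(N_\varphi)=q$, and every section of $N_\varphi$ comes from a variation of these polynomials. Choose general distinct points $z_1,\dots,z_q\in\C$, and general hyperplanes $\{l_j=0\}$ tangent to $\varphi$ at $z_j$. Each contact has order exactly two, and the linear forms $s\mapsto l_j(s(z_j))$ form a basis of $H^0(N_\varphi)^*$. Let $F_j$ be the product of $l_j$ by a form of degree $d_j-1$ not vanishing at $\varphi(z_j)$. The $2q$ equations
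\[
(F_j\circ\varphi)(z_j)=0,\qquad(F_j\circ\varphi)'(z_j)=0
\]
then have a surjective differential with respect to $(\varphi,z_1,\dots,z_q)$. So all nearby families admit a curve of degree $e$ having a contact of order two with each member. This is a constructible condition, hence it holds on a dense Zariski open subset of $\mathcal A$.

The restriction $f$ of such a curve to $\C$ satisfies $T_f(r)=e\log r+O(1)$, so that $T_f(9r)\leq2\,T_f(r)$ for large $r$. For every $J$,
\[
N^{[1]}_f(r,D^J)\leq\Big(\deg D^J-\frac{q-|J|}e\Big)\,T_f(r)+O(1).
\]
If $|J|=O(\log q)$, then $(q-|J|)/e$ tends to $n+1$ as $e\to\infty$. Thus $n+1$ cannot be lowered.
\end{proof}

\end{document}
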